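\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\NN}{\mathsf{N}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\pd}{\mathsf{p}_d}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The Optimal Constant in Pleijel's Theorem]{The Optimal Constant in Pleijel's Nodal Domain Theorem in Dimensions Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Pleijel's theorem, the $k$th Dirichlet eigenfunction of a bounded domain in $\R^d$ has at most $(\gamma_d+o(1))k$ nodal domains, for an explicit $\gamma_d<1$. We identify the optimal constant for every $d\ge3$. It is the normalized density of the best packing of space by disjoint sets of a given fundamental frequency. Every smooth domain attains it after the removal of a suitable sequence of balls converging to one boundary point. We also show that the optimal constant is at least $\gamma_d/90$. Thus Pleijel's constant is sharp up to a factor independent of the dimension. Boxes, which are conjectured to be extremal in the plane, are not extremal for any $d\ge3$, and fall short by a factor exponential in $d$.
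\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The nodal domains of an eigenfunction are the connected components of the set where it does not vanish. Courant proved that the $k$th Dirichlet eigenfunction of a bounded domain in $\R^d$ has at most $k$ of them \cite{Cou}. Pleijel showed that this bound overshoots by a constant factor when $k$ is large \cite{Ple}. His argument, extended to higher dimensions and to manifolds in \cite{BM,Pee}, combines the Faber--Krahn inequality with Weyl's law. It bounds the nodal count by $(\gamma_d+o(1))k$, where
\[
\gamma_d=\frac{(2\pi)^d}{\omega_d^2\,\Lambda^{d/2}},
\]
and $\omega_d$ and $\Lambda=\Lambda_d$ are the volume and first Dirichlet eigenvalue of the unit ball. For example, $\gamma_2=0.691\ldots$ and $\gamma_3=0.455\ldots$.

The best constant in this theorem has remained unknown. Equality in Pleijel's argument would require space to be tiled by balls. Bourgain used this observation to lower $\gamma_2$ by about $3\cdot10^{-9}$ \cite{Bou}, and related small improvements are due to Steinerberger \cite{Ste} and Donnelly \cite{Don}. In the other direction, the largest values that we know of in the literature come from boxes with generic side lengths, which give
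\[
\beta_d=\frac{2^d}{\omega_d\,d^{d/2}}
\]
(see \cite{Bob,HH}). Polterovich conjectured that $\beta_2=2/\pi$ is the optimal constant for planar domains \cite{Pol}. The gap between the two bounds grows quickly with the dimension, since $\beta_d/\gamma_d=(e/2\pi+o(1))^{d/2}$.

Pleijel's argument uses only two properties of nodal domains: they are disjoint, and each has first eigenvalue at most $\lambda_k$. It is therefore a statement about packings, and its best possible form is given by the theory of spectral minimal partitions \cite{CL,HH,HHT}. One would expect nodal domains to be much more constrained than the cells of a packing. They all come from one analytic function, and neighboring domains must have opposite signs, which an efficient pattern such as the honeycomb does not allow.

The role of such sign constraints is clearest for graphs, where Courant's theorem has an exact counterpart \cite{DGLS}. McKenzie and Urschel \cite{MU} extended it to arbitrary symmetric matrices. They decompose the underlying signed graph into nodal subgraphs, and bound the number of pieces in terms of the frustration index, which measures how far the sign constraints are from being satisfiable. Their work suggests asking when a nodal count is governed by the eigenvalue equation, and when it is governed only by a packing problem.

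We show that for Pleijel's theorem in dimension $d\ge3$, the packing problem is the only constraint. We then solve the packing problem up to an absolute constant factor. In Appendix \ref{sec:signed}, we observe that a packing argument also proves the conjecture of \cite{MU} on signed Erd\H os--R\'enyi graphs.

\subsection{Definitions, Notation, and Results}
For a bounded open set $\Omega\subset\R^d$, let $|\Omega|$ be its volume and $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ its Dirichlet eigenvalues, with $\lambda_1(\emptyset)=\infty$. We write $\Delta_\Omega$ for the Dirichlet Laplacian. A \emph{domain} is a connected open set, and it is \emph{smooth} if its boundary is a $C^\infty$ hypersurface. All functions are real, and all balls have positive radius.

\begin{definition}
Let $\NN_k(\Omega)$ be the largest number of nodal domains of an eigenfunction with eigenvalue $\lambda_k(\Omega)$. The \emph{Pleijel constant} of $\Omega$ is $\Pl(\Omega)=\limsup_{k\to\infty}\NN_k(\Omega)/k$.
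\end{definition}

\begin{definition}
Let $\PP(\Omega,\lambda)$ be the largest number of pairwise disjoint open sets $D\subset\Omega$ with $\lambda_1(D)\le\lambda$. The \emph{packing density} $\kappa_d$ and the \emph{packing constant} $\pd$ are
\[
\kappa_d=\sup_{\lambda>0}\frac{\PP\big((0,1)^d,\lambda\big)}{\lambda^{d/2}},\qquad \pd=\frac{(2\pi)^d}{\omega_d}\,\kappa_d .
\]
\end{definition}

The normalization of $\pd$ comes from Weyl's law. In Section \ref{sec:upper} we prove the essentially known bound $\Pl(\Omega)\le\pd$. Our main result, proved in Section \ref{sec:construction}, is that this bound is attained.

\begin{theorem}\label{thm:main}
Let $d\ge3$. Then
\[
\max\big\{\Pl(\Omega)\;:\;\Omega\subset\R^d\text{ bounded and open}\big\}=\pd .
\]
More precisely, let $\Omega_0$ be any bounded smooth domain, let $x_0\in\partial\Omega_0$, and let $r>0$. There is a sequence of pairwise disjoint closed balls in $\Omega_0\cap B(x_0,r)$, accumulating only at $x_0$, whose removal leaves a domain $\Omega$ with $\Pl(\Omega)=\pd$. The limit superior is attained along a sequence of simple eigenvalues.
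\end{theorem}

The boundary of $\Omega$ is smooth except at $x_0$. Although we change $\Omega_0$ only near this point, the nodal domains that we count fill almost all of $\Omega$. Those belonging to one eigenfunction all have the same sign, and are separated by thin layers of the opposite sign. This is how the sign constraint is avoided. The proof has the following steps.

\begin{enumerate}
\item In each cell of an optimal packing, find a solution of $-\Delta w=\mu w$ that is positive somewhere and negative near the boundary of the cell.
\item Approximate all of these solutions at once by a single solution, driven by Dirichlet data on a small sphere.
\item Inside the sphere, build two nearly resonant chambers, one supplying the positive part of the data and one the negative part. This turns the solution into an eigenfunction of a Schr\"odinger operator with a nonnegative singular potential.
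\item Make the eigenvalue simple, and replace the potential by finitely many small holes.
\item Repeat at higher and higher energies, closer and closer to $x_0$.
\end{enumerate}

Several of the tools are classical. Step (2) is the Runge-type theorem of Lax and Malgrange \cite{Lax,Mal}, which Enciso and Peralta-Salas used to prescribe level sets of solutions to elliptic equations \cite{EP}. Detecting a nodal domain by a sign barrier is the device of Nazarov and Sodin \cite{NS}. The holes in Step (4) come from \cite{CM,RT}, and the operators in Step (3) are relaxed Dirichlet problems in the sense of \cite{DM}. The freedom to join points by disjoint tubes when $d\ge3$ also underlies Colin de Verdi\`ere's construction of high multiplicities \cite{CdV}. The main new step is (3). The data in Step (2) may change sign an enormous number of times, but two chambers always suffice, so the construction fits in a ball of negligible volume.

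In Section \ref{sec:poisson}, we estimate the packing constant.

\begin{theorem}\label{thm:packing}
For every $d\ge2$,
\[
\frac{\gamma_d}{90}\le\pd\le\gamma_d .
\]
\end{theorem}

Together, the two theorems show that Pleijel's constant cannot be improved by more than a factor of $90$ in any dimension $d\ge 3$. This may be surprising, since a packing of equal balls covers only an exponentially small fraction of space. We use balls that overlap, and divide the overlaps by the Voronoi rule. The idea of building nearly spherical cells from random translates of one profile is from \cite{KORW}, and \cite{AK} connects it with Dirichlet eigenfunctions. Those papers estimate surface area up to a constant factor. Here a constant factor in the eigenvalue would cost an exponential factor in the density, so we need the eigenvalue up to a factor $1+O(1/d)$.

Our results leave three questions open. We do not compute $\pd$ exactly; already for $d=2$ this is the honeycomb problem for eigenvalues \cite{CL,HH}. We do not know the optimal constant among domains that are smooth at every boundary point. Finally, Theorem \ref{thm:main} needs $d\ge3$, so it does not decide Polterovich's planar conjecture.

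Before turning to the proofs, we check that boxes are not extremal in any dimension covered by Theorem \ref{thm:main}.

\begin{proposition}\label{prop:box}
For every $d\ge2$, $\pd>\beta_d$.
\end{proposition}

\begin{proof}
For small $\epsilon>0$, let $C_\epsilon=\{(x,y):0<x<1,\ |y|<\tfrac12-\epsilon\cos2\pi x\}$. Its translates by the lattice generated by $(1,0)$ and $(\frac12,1)$ are disjoint, and this lattice has covolume one. The normalized ground state of $C_0$ is $2\sin\pi x\cos\pi y$, so Hadamard's variational formula gives
\[
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\lambda_1(C_\epsilon)=2\int_0^14\pi^2\sin^2(\pi x)\cos(2\pi x)\,dx=-2\pi^2 .
\]
Hence $C_\epsilon\times(0,1)^{d-2}$ has first eigenvalue $\lambda<d\pi^2$, and its translates pack $\R^d$ with one cell per unit volume. Counting the cells in a large cube and rescaling, we get $\kappa_d\ge\lambda^{-d/2}>(d\pi^2)^{-d/2}$. This is the stated inequality.
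\end{proof}

\section{Upper Bounds from Packings}\label{sec:upper}

We use three standard facts about a bounded open set $\Omega$, none of which needs boundary regularity. First, a nodal domain $D$ of an eigenfunction with eigenvalue $\lambda$ satisfies $\lambda_1(D)\le\lambda$ \cite{MP}. Second, Weyl's law holds \cite{FLW}:
\begin{equation}\label{eq:weyl}
k=(1+o(1))\,(2\pi)^{-d}\,\omega_d\,|\Omega|\,\lambda_k(\Omega)^{d/2}.
\end{equation}
Third, the Faber--Krahn inequality $|D|\ge\omega_d(\Lambda/\lambda_1(D))^{d/2}$ gives
\begin{equation}\label{eq:fk}
\PP(\Omega,\lambda)\le\frac{|\Omega|\,\lambda^{d/2}}{\omega_d\Lambda^{d/2}} .
\end{equation}
In particular $\pd\le\gamma_d$. The next statement is familiar from the study of minimal partitions (see \cite{CL,HH}), and we include a proof that covers all bounded open sets.

\begin{proposition}\label{prop:upper}
For every nonempty bounded open set $\Omega\subset\R^d$,
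\[
\lim_{\lambda\to\infty}\lambda^{-d/2}\,\PP(\Omega,\lambda)=\kappa_d|\Omega|\qquad\text{and}\qquad\Pl(\Omega)\le\pd .
\]
\end{proposition}

\begin{proof}
We have $\PP(t\Omega,\lambda)=\PP(\Omega,t^2\lambda)$. Fix $\mu>0$. As $\lambda\to\infty$, the set $\Omega$ contains $(1-o(1))|\Omega|(\lambda/\mu)^{d/2}$ disjoint cubes of side $(\mu/\lambda)^{1/2}$. Each contains $\PP((0,1)^d,\mu)$ disjoint sets with first eigenvalue at most $\lambda$. Taking the supremum over $\mu$ shows that the limit inferior is at least $\kappa_d|\Omega|$.

Now let $O$ be open with $\overline O\subset\Omega$, and let $Q$ be an open cube containing $\Omega$. Then
\[
\PP(O,\lambda)+\PP(Q\setminus\overline O,\lambda)\le\PP(Q,\lambda)\le\kappa_d|Q|\lambda^{d/2}.
\]
Applying the lower bound to $Q\setminus\overline O$, we find $\limsup\lambda^{-d/2}\PP(O,\lambda)\le\kappa_d|\overline O|\le\kappa_d|\Omega|$.

Given $\epsilon>0$, choose $O$ and a compact set $K\subset O$ with $|\Omega\setminus K|<\epsilon$. Take smooth functions with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ has compact support in $O$ and $\chi_2$ vanishes near $K$. The identity
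\[
\sum_{i=1}^2\int|\nabla(\chi_if)|^2=\int|\nabla f|^2+\int\big(|\nabla\chi_1|^2+|\nabla\chi_2|^2\big)f^2
\]
shows that every open $D\subset\Omega$ satisfies $\min\{\lambda_1(D\cap O),\lambda_1(D\setminus K)\}\le\lambda_1(D)+C$, with $C$ independent of $D$. Therefore
\[
\PP(\Omega,\lambda)\le\PP(O,\lambda+C)+\PP(\Omega\setminus K,\lambda+C).
\]
We bound the last term by \eqref{eq:fk} and let $\epsilon\to0$, which proves the limit. The bound on $\Pl(\Omega)$ follows from $\NN_k(\Omega)\le\PP(\Omega,\lambda_k(\Omega))$ and \eqref{eq:weyl}.
\end{proof}

\section{Domains Attaining the Packing Bound}\label{sec:construction}

In this section $d\ge3$, and we prove Theorem \ref{thm:main}. We first record a way of detecting nodal domains that survives perturbation.

\begin{definition}
A compact set $K$ is a \emph{pocket} of a continuous function $u$ if $u<0$ on $\partial K$ and $u>0$ at some point of $K$.
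\end{definition}

The interior of a pocket contains a nodal domain of $u$, so $N$ disjoint pockets give at least $N$ nodal domains. A pocket of $u$ is also a pocket of every function that is uniformly close enough to $u$ on $K$. Parts I--IV below prove the following proposition, and Part V iterates it.

\begin{proposition}\label{prop:step}
Let $\Omega$ be a bounded smooth domain, and let $B$ be an open ball with $\overline B\subset\Omega$. For all sufficiently large $\lambda$, the following holds. Suppose $D_1,\dots,D_N\subset\Omega\setminus\overline B$ are disjoint open sets with $\lambda_1(D_i)\le\lambda$. Then there is a finite union $H\subset B$ of disjoint closed balls such that $\Omega\setminus H$ has a simple Dirichlet eigenvalue in $(\lambda,\lambda+1)$, with an eigenfunction that has a pocket $K_i\subset D_i$ for every $i$.
\end{proposition}

Fix an open ball $B_0$ with $\overline{B_0}\subset B$. Fix open balls $C_+$ and $C_-$ with disjoint closures contained in $B_0$, and an open ball $D_0$ with closure in $B\setminus\overline{B_0}$. We take $\lambda$ larger than the first eigenvalues of $C_+$, $C_-$ and $D_0$, and write
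\[
\Omega'=\Omega\setminus\overline{B_0},\qquad S=\partial B_0 .
\]
The set $\Omega'$ is a smooth domain containing $D_0,D_1,\dots,D_N$. The extra cell $D_0$ will be used to make the eigenvalue simple.

\subsection{Part I: Solutions in the Cells}

\begin{claim}\label{claim:local}
There are a number $\mu\in(\lambda,\lambda+1)$ that is not a Dirichlet eigenvalue of $\Omega'$, compact sets $K_i\subset D_i$ for $0\le i\le N$, and a solution of $-\Delta w=\mu w$ in a neighborhood of $K=\bigcup_iK_i$, such that $\Omega'\setminus K$ is connected and every $K_i$ is a pocket of $w$.
\end{claim}

\begin{proof}
Choose open sets $G_i$ with smooth boundary, compactly contained in $D_i$, with $\lambda_1(G_i)<\lambda+\frac12$. The set $Z=\Omega'\setminus\bigcup_iG_i$ has finitely many components. Let $\Gamma\subset\Omega'$ be a polygonal path that meets all of them, and remove the closed $s$-neighborhood of $\Gamma$ from every $G_i$. Segments have zero capacity when $d\ge3$, so for small $s$ we still have $\lambda_1(G_i)<\lambda+\frac12$. After this change, $Z$ is connected, and each $G_i$ has an exterior ball at each of its boundary points.

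Choose $\mu\in(\lambda+\frac12,\lambda+1)$ that is not an eigenvalue of $\Omega'$ or of any $G_i$. Let $z\in H^1_0(G_i)$ solve $-\Delta z-\mu z=-\mu$, and put $w=z-1$ on $G_i$. Then $-\Delta w=\mu w$. By the exterior ball condition, $w$ is continuous on $\overline{G_i}$ and equals $-1$ on $\partial G_i$. Testing the equation for $z$ against a ground state $\psi\ge0$ of $G_i$ gives
\[
\int z\psi=\frac{\mu}{\mu-\lambda_1(G_i)}\int\psi>\int\psi .
\]
Hence $w>0$ somewhere in $G_i$.

Take $t>0$ so small that $w<0$ at all points of each $G_i$ within distance $t$ of $\partial G_i$. Then $K_i=\{x\in G_i:\dist(x,\partial G_i)\ge t\}$ is a pocket of $w$. Every point of $G_i\setminus K_i$ is joined to $\partial G_i\subset Z$ by a segment that avoids $K$, so $\Omega'\setminus K$ is connected.
\end{proof}

\subsection{Part II: One Solution for All Cells}
For $h\in C^\infty(S)$, let $U_h$ be the solution of
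\[
-\Delta U_h=\mu U_h\ \text{ in }\Omega',\qquad U_h=h\ \text{ on }S,\qquad U_h=0\ \text{ on }\partial\Omega .
\]

\begin{claim}\label{claim:runge}
There is a function $h=h_+-h_-$ such that every $K_i$ is a pocket of $U_h$. Here $h_+$ and $h_-$ are smooth, nonnegative and not identically zero. They are supported in finitely many pairwise disjoint small closed caps of $S$, and each cap meets the support of only one of them.
\end{claim}

\begin{proof}
Let $\mathcal G(x,y)$ be the Dirichlet Green's function of $-\Delta-\mu$ on $\Omega'$. Let $\mathcal P(x,y)$ be the Poisson kernel, which is smooth on $K\times S$. We claim that $w|_K$ lies in the closed span of $\{\mathcal P(\cdot,y):y\in S\}$ in $C(K)$.

Let $\tau$ be a signed measure on $K$ that annihilates this family, and put $v=\int\mathcal G(x,\cdot)\,d\tau(x)$. Then $(-\Delta-\mu)v=\tau$ in $\Omega'$, and both $v$ and its normal derivative vanish on $S$. By Holmgren's theorem, $v$ vanishes near $S$. Since $v$ is analytic on the connected set $\Omega'\setminus K$, it is supported in $K$. For a cutoff $\chi$ equal to one near $K$ and supported where $w$ is defined,
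\[
\int w\,d\tau=\big\langle v,(-\Delta-\mu)(\chi w)\big\rangle=0 .
\]
The claim about the closed span now follows from the Hahn--Banach theorem.

Consequently, some finite sum $\sum_la_l\mathcal P(\cdot,y_l)$, with distinct points $y_l\in S$, has every $K_i$ as a pocket. Adding a small term if necessary, we may assume that the $a_l$ take both signs. Replace the point mass at each $y_l$ by a smooth probability density supported in a sufficiently small cap around $y_l$.
\end{proof}

\subsection{Part III: Two Resonant Chambers}
Choose smooth domains $R_+,R_-\subset B_0$ with disjoint closures, such that
\[
C_\pm\subset R_\pm\qquad\text{and}\qquad\partial R_\pm\text{ contains a neighborhood in $S$ of }\supp h_\pm .
\]
To do so, place a thin lens in $B_0$ against each cap, join it to $C_+$ or $C_-$ by a thin tube according to the sign of $h$ on the cap, and smooth the junctions. Because $d\ge3$, the tubes can be taken disjoint from each other and from all the other pieces. Let $\theta_\pm=\lambda_1(R_\pm)$, and note that $\theta_\pm\le\lambda_1(C_\pm)<\mu$.

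For $\delta>0$, let $U_\pm$ solve
\[
(-\Delta-\theta_\pm+\delta)U_\pm=0\ \text{ in }R_\pm,\qquad U_\pm=\pm h_\pm\ \text{ on }\partial R_\pm,
\]
where $h_\pm$ is extended by zero. Define $U$ on $\Omega$ to be $U_h$ on $\overline{\Omega'}$, $U_\pm$ on $\overline{R_\pm}$, and zero elsewhere. The boundary values agree, so $U$ is continuous and belongs to $H^1_0(\Omega)$. Let $\nu$ denote the outward normal of $R_\pm$. On $\supp h_\pm$, it is also the outward normal of $B_0$.

\begin{claim}\label{claim:jump}
If $\delta$ is small enough, then $\pm(\partial_\nu U_h-\partial_\nu U_\pm)>0$ on $\supp h_\pm$.
\end{claim}

\begin{proof}
Let $\psi_\pm>0$ be the normalized ground state of $R_\pm$. By Green's formula,
\[
\int_{R_\pm}U_\pm\psi_\pm=\pm\frac{a_\pm}{\delta},\qquad\text{where }a_\pm=\int_{\partial R_\pm}h_\pm\,|\partial_\nu\psi_\pm|>0 .
\]
The eigenvalue $\theta_\pm$ is simple, so the part of $U_\pm$ orthogonal to $\psi_\pm$ stays bounded in $L^2$ as $\delta\to0$. Elliptic regularity then gives $U_\pm=\pm a_\pm\delta^{-1}\psi_\pm+O(1)$ in $C^1(\overline{R_\pm})$. By Hopf's lemma, $\partial_\nu\psi_\pm$ is negative and bounded away from zero on $\partial R_\pm$. Hence $\pm\partial_\nu U_\pm\to-\infty$ uniformly, while $U_h$ does not depend on $\delta$.
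\end{proof}

Fix such a $\delta$. Let $\Sigma=S\cup\partial R_+\cup\partial R_-$, with surface measure $\sigma$. Define $m:\Sigma\to(0,\infty]$ and $V:\Omega\to[0,\infty)$ by
\[
m=\begin{cases}\dfrac{\partial_\nu U_h-\partial_\nu U_\pm}{h}&\text{where }h_\pm>0,\\[2mm] \infty&\text{elsewhere,}\end{cases}
\qquad\quad
V=\begin{cases}\mu-\theta_\pm+\delta&\text{on }R_\pm,\\ \mu+1&\text{on }B_0\setminus(R_+\cup R_-),\\ 0&\text{elsewhere.}\end{cases}
\]
The function $m$ is positive by Claim \ref{claim:jump}. Consider the quadratic form
\[
q(v)=\int_\Omega\big(|\nabla v|^2+Vv^2\big)+\int_\Sigma m\,v^2\,d\sigma ,
\]
defined on those $v\in H^1_0(\Omega)$ for which it is finite, with the convention $\infty\cdot0=0$. This form is closed and densely defined in $L^2(\Omega)$. It defines a positive self-adjoint operator $L$ with compact inverse. Let $E=\ker(L-\mu)$. Every $v\in E$ satisfies $-\Delta v=\mu v$ in $\Omega'$, and so is analytic there.

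\begin{claim}\label{claim:eigen}
The function $U$ belongs to $E$. Moreover, there are finitely many points $x_1,\dots,x_s\in K_0$ such that the elements of $E$ vanishing at all of them are exactly the multiples of $U$.
\end{claim}

\begin{proof}
The function $U$ vanishes where $m=\infty$, and $mh$ is bounded on $\{h\ne0\}$, so $q(U)<\infty$. Any $v$ in the form domain has zero trace almost everywhere on $\{m=\infty\}$. Green's formula on $\Omega'$, $R_+$ and $R_-$ therefore gives
\[
\int_\Omega\big(\nabla U\cdot\nabla v+(V-\mu)Uv\big)=\sum_\pm\int_{\{h_\pm>0\}}(\partial_\nu U_\pm-\partial_\nu U_h)\,v\,d\sigma=-\int_\Sigma m\,Uv\,d\sigma .
\]
Thus $U\in E$.

The pocket $K_0$ contains a nodal domain $G$ of $U$. Since $U|_G$ is a positive Dirichlet eigenfunction of the domain $G$, we have $\mu=\lambda_1(G)$, and this eigenvalue is simple. Suppose $v\in E$ vanishes on $\partial G$. Then $v|_G$ is also a Dirichlet eigenfunction with eigenvalue $\mu$, or is zero. Hence $v'=v-cU$ vanishes on $G$ for some constant $c$, and by analyticity it vanishes on $\Omega'$. It follows that $v'$ has zero trace on all of $\Sigma$. By the choice of $V$,
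\[
0=q(v')-\mu\int_\Omega v'^2\ge\delta\int_{R_+\cup R_-}v'^2+\int_{B_0\setminus(R_+\cup R_-)}v'^2 ,
\]
so $v'=0$. We have shown that the elements of $E$ vanishing on $\partial G$ are the multiples of $U$. As $E$ is finite dimensional, finitely many points of $\partial G$ suffice.
\end{proof}

\subsection{Part IV: Replacing the Potential by Holes}
All operators from now on are positive, have compact inverse, and act as $-\Delta$ in a fixed neighborhood of $K_1\cup\dots\cup K_N$. We extend their inverses by zero to $L^2(\R^d)$. Call such an operator \emph{good} if it has a simple eigenvalue in $(\lambda,\lambda+1)$, with an eigenfunction for which $K_1,\dots,K_N$ are pockets.

Being good is an open condition with respect to the operator norm of the inverse. Indeed, a simple eigenvalue persists under small perturbations, and its normalized eigenfunction moves continuously in $L^2$. Interior elliptic estimates upgrade this to uniform continuity on each $K_i$.

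The last approximation we need is the construction of Cioranescu and Murat \cite{CM}; see also \cite{RT}. We recall their argument, since our potential is not constant.

\begin{lemma}\label{lem:holes}
Let $W\ge0$ be continuous with compact support in $\Omega$. For $\ell>0$, let $H_\ell$ be the union of the closed balls $\overline B(z,r_z)$ over $z\in\ell\mathbb Z^d$ with $W(z)>0$, where $d(d-2)\omega_d\,r_z^{d-2}=\ell^dW(z)$. Then $(-\Delta_{\Omega\setminus H_\ell})^{-1}\to(-\Delta_\Omega+W)^{-1}$ in operator norm as $\ell\to0$.
\end{lemma}

\begin{proof}
Note that $(r_z/\ell)^{d-2}=O(\ell^2)$, so the balls are disjoint for small $\ell$. Let $\chi_\ell$ be the continuous function that is zero on $H_\ell$, harmonic on each annulus $r_z<|x-z|<\ell/2$, and one elsewhere. Then $0\le\chi_\ell\le1$ and $\chi_\ell\rightharpoonup1$ weakly in $H^1(\Omega)$. Outside $H_\ell$ we have $-\Delta\chi_\ell=\tau_\ell$, where $\tau_\ell$ is uniform on each sphere $|x-z|=\ell/2$, with mass $(1+O(\ell^2))\ell^dW(z)$. The means of a function $g$ over this sphere and over the circumscribed cube $Q_z$ differ by at most $C\ell^{1-d/2}\|\nabla g\|_{L^2(Q_z)}$. Hence $\tau_\ell\to W$ in the norm of $H^{-1}(\Omega)$.

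Suppose $f_\ell\rightharpoonup f$ in $L^2$, and let $v_\ell=(-\Delta_{\Omega\setminus H_\ell})^{-1}f_\ell$. Along a subsequence, $v_\ell\to v$ weakly in $H^1_0(\Omega)$ and strongly in $L^2$. Testing with $\chi_\ell\psi$, where $\psi\in C_c^\infty(\Omega)$, gives
\[
\int\chi_\ell\,\nabla v_\ell\cdot\nabla\psi+\langle\tau_\ell,\psi v_\ell\rangle-\int v_\ell\,\nabla\psi\cdot\nabla\chi_\ell=\int f_\ell\,\chi_\ell\,\psi .
\]
In the limit, $-\Delta v+Wv=f$. Thus $v_\ell\to(-\Delta_\Omega+W)^{-1}f$ strongly in $L^2$ whenever $f_\ell\rightharpoonup f$, which implies convergence in norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
We modify $L$ four times, and obtain a good operator each time.

By Claim \ref{claim:eigen}, the form $\sum_lv(x_l)^2$ on $E$ is nonnegative, with kernel spanned by $U$. Replace the point masses at $x_1,\dots,x_s$ by narrow bumps. This gives a continuous function $J\ge0$, compactly supported in $B$, such that the form $\int Jv^2$ on $E$ has a simple lowest eigenvalue, with eigenvector $U'$ as close to $U$ as we like. In particular, we may assume that $K_1,\dots,K_N$ are pockets of $U'$. By first order perturbation theory \cite[Chapters II and VII]{Kato}, for small $\epsilon>0$ the operator $L+\epsilon J$ has a simple eigenvalue, which tends to $\mu$ as $\epsilon\to0$, and whose eigenfunction tends to $U'$. Hence $L+\epsilon J$ is good for some $\epsilon>0$.

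Next, replace $m$ by $\min(m,T)$. As $T\to\infty$, the resulting forms increase to the form of $L+\epsilon J$. By the monotone convergence theorem for forms \cite{Sim}, the inverses decrease strongly to $(L+\epsilon J)^{-1}$. A decreasing family of positive compact operators that converges strongly converges in norm. So for some finite $T$, the operator with form $\int|\nabla v|^2+\int v^2\,d\tau$ on $H^1_0(\Omega)$ is good, where
\[
\tau=(V+\epsilon J)\,dx+\min(m,T)\,d\sigma .
\]
This measure is compactly supported in $B$.

By the trace theorem, $\int v^2\,d\tau\le C\|v\|_{H^{3/4}(\R^d)}^2$. Also $\|v(\cdot+y)-v\|_{H^{3/4}}\le C|y|^{1/4}\|v\|_{H^1}$. If $W$ is the mollification of $\tau$ at a small scale $t$, then $W\in C_c^\infty(B)$, $W\ge0$, and
\[
\Big|\int Wv^2-\int v^2\,d\tau\Big|\le Ct^{1/4}\|v\|_{H^1}^2 .
\]
So the inverses again converge in norm as $t\to0$, and $-\Delta_\Omega+W$ is good for small $t$.

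Finally, by Lemma \ref{lem:holes}, the operator $-\Delta_{\Omega\setminus H_\ell}$ is good for small $\ell$. For such $\ell$, the set $H_\ell$ is a finite union of disjoint closed balls in $B$.
\end{proof}

\subsection{Part V: Passing to the Limit}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is Proposition \ref{prop:upper}. For the construction, we define smooth domains $\Omega_0\supset\Omega_1\supset\cdots$ and radii $r=r_1>r_2>\cdots$ inductively.

Suppose $\Omega_{j-1}$ and $r_j$ have been chosen. Take an open ball $B_j$ with closure in $\Omega_{j-1}\cap B(x_0,r_j)$. By Proposition \ref{prop:upper}, we can choose $t_j\ge j$, large enough for Proposition \ref{prop:step} to apply, such that
\begin{equation}\label{eq:many}
N_j:=\PP(\Omega_{j-1}\setminus\overline{B_j},\,t_j)\ge(1-1/j)\,\kappa_d\,|\Omega_{j-1}\setminus\overline{B_j}|\;t_j^{d/2}.
\end{equation}
Proposition \ref{prop:step} gives a smooth domain $\Omega_j$, obtained from $\Omega_{j-1}$ by removing finitely many disjoint closed balls in $B_j$. It has a simple eigenvalue in $(t_j,t_j+1)$ whose eigenfunction has $N_j$ disjoint pockets.

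Since $x_0\notin\Omega_j$, the sets $\Omega_j\setminus\overline B(x_0,s)$ increase to $\Omega_j$ as $s\to0$. Their inverse Dirichlet Laplacians therefore increase to that of $\Omega_j$, strongly and hence in norm. The inverse Dirichlet Laplacian is monotone in the domain. So we can choose $r_{j+1}<r_j/2$ such that $\overline B(x_0,2r_{j+1})$ misses $\overline{B_j}$ and the $N_j$ pockets, and such that the following holds: every open set $O$ with
\begin{equation}\label{eq:sandwich}
\Omega_j\setminus\overline B(x_0,r_{j+1})\subset O\subset\Omega_j
\end{equation}
has a simple eigenvalue in $(t_j,t_j+1)$ whose eigenfunction has the same $N_j$ pockets. This completes the inductive step.

Let $\Omega=\bigcap_j\Omega_j$. The removed balls are pairwise disjoint and accumulate only at $x_0$, so $\Omega$ is open and connected. It satisfies \eqref{eq:sandwich} for every $j$. Hence $\Omega$ has simple eigenvalues $\lambda_{k_j}(\Omega)\in(t_j,t_j+1)$ with $\NN_{k_j}(\Omega)\ge N_j$. Since $|\Omega_{j-1}\setminus\overline{B_j}|\to|\Omega|$, combining \eqref{eq:many} with Weyl's law \eqref{eq:weyl} for $\Omega$ gives
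\[
\liminf_{j\to\infty}\frac{\NN_{k_j}(\Omega)}{k_j}\ge\frac{\kappa_d|\Omega|}{(2\pi)^{-d}\omega_d|\Omega|}=\pd .\qedhere
\]
\end{proof}

\section{Packings from a Poisson Process}\label{sec:poisson}

In this section $d\ge2$, and we prove the lower bound in Theorem \ref{thm:packing}. The upper bound was obtained from \eqref{eq:fk}.

\subsection{Part I: The Cost of One Overlap}
Let $\mathbb B$ be the open unit ball, and let $\varphi\ge0$ be its ground state, normalized in $L^2$ and extended by zero. It is Lipschitz, radial, and strictly decreasing in the radius on $\mathbb B$. We need two facts:
\begin{equation}\label{eq:ball}
\Lambda\ge\frac{d^2}{4},\qquad\Lambda\Big(\int\varphi\Big)^2=2d\,\omega_d .
\end{equation}
The first is Cheeger's inequality for the ball. For the second, let $b$ be the value of $|\nabla\varphi|$ on $\partial\mathbb B$. Integrating the eigenvalue equation gives $\Lambda\int\varphi=d\omega_db$, and Rellich's identity gives $d\omega_db^2=2\Lambda$.

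For $t\ge0$ and $\xi\in\R^d$, define
\[
F(t,\xi)=\int_{\{\varphi>t\}}\Big(|\nabla\varphi(x)-\xi|^2-\Lambda\,(\varphi(x)-t)^2\Big)\,dx .
\]

\begin{lemma}\label{lem:overlap}
We have $F\ge0$, $F(0,0)=0$, and
\[
\int_{\mathbb B}F\big(\varphi(y),\nabla\varphi(y)\big)\,dy=2d\,\omega_d .
\]
\end{lemma}

\begin{proof}
The function $g=(\varphi-t)_+$ lies in $H^1_0(\mathbb B)$, so $\int\nabla g=0$ and
\[
F(t,\xi)=\int\big(|\nabla g|^2-\Lambda g^2\big)+|\xi|^2\,\big|\{\varphi>t\}\big|\ge0 .
\]
Clearly $F(0,0)=0$. The integral in the statement is the integral of the symmetric function
\[
|\nabla\varphi(x)-\nabla\varphi(y)|^2-\Lambda\big(\varphi(x)-\varphi(y)\big)^2
\]
over the set $\{\varphi(x)>\varphi(y)\}\subset\mathbb B\times\mathbb B$. It therefore equals half of the integral over $\mathbb B\times\mathbb B$. Expanding the squares, this half is
\[
\omega_d\Lambda-\Big|\int\nabla\varphi\Big|^2-\Lambda\omega_d+\Lambda\Big(\int\varphi\Big)^2=2d\,\omega_d,
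\]
by \eqref{eq:ball}.
\end{proof}

\subsection{Part II: The Typical Cell}
Let $\Pi$ be a Poisson process in $\R^d$ with intensity $\rho=1/(6\omega_d)$. Define
\[
M(x)=\sup_{z\in\Pi}\varphi(x-z),\qquad f=(\varphi-M)_+ .
\]
The set $\{f>0\}$ is the part of $\mathbb B$ that is closer to the origin than to any point of $\Pi$. Almost surely $f$ is Lipschitz, so it belongs to $H^1_0(\{f>0\})$. Put
\[
X=\int\big(|\nabla f|^2-\Lambda f^2\big),\qquad Y=\int f^2 .
\]
Then $X\ge0$ and $0\le Y\le1$.

\begin{lemma}\label{lem:cell}
With probability at least $1/2$, we have $Y>0$ and $X\le dY$. On this event, $\lambda_1(\{f>0\})\le\Lambda+d$.
\end{lemma}

\begin{proof}
For fixed $x$, the function $M$ is almost surely differentiable at $x$, and the law of $(M(x),\nabla M(x))$ does not depend on $x$. By Fubini's theorem,
\[
\E X=\E\,F\big(M(0),\nabla M(0)\big).
\]
Almost surely, the pair $(M(0),\nabla M(0))$ is either $(0,0)$ or $(\varphi(-z),\nabla\varphi(-z))$ for some $z\in\Pi\cap\mathbb B$. Since $F\ge0$ and $F(0,0)=0$, we may bound $F(M(0),\nabla M(0))$ by the sum over all such $z$. Campbell's formula and Lemma \ref{lem:overlap} give
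\[
\E X\le\rho\cdot2d\,\omega_d=\frac d3 .
\]
For each $x$, we have $M(x)=0$ with probability $e^{-\rho\omega_d}\ge5/6$, so $\E Y\ge5/6$. Using $Y\le1$ and $X\ge0$,
\[
\Pr(Y>0,\ X\le dY)\ge\E\big[Y\,\mathbf 1_{X\le dY}\big]\ge\E Y-\frac{\E X}{d}\ge\frac56-\frac13=\frac12 .
\]
On this event, the Rayleigh quotient of $f$ is $\Lambda+X/Y\le\Lambda+d$.
\end{proof}

\subsection{Part III: Counting Cells}

\begin{proof}[Proof of Theorem \ref{thm:packing}]
For $z\in\Pi$, let $D_z$ be the intersection of $B(z,1)$ with the open Voronoi cell of $z$. These sets are open and pairwise disjoint. By the Mecke formula \cite{LP} and Lemma \ref{lem:cell}, the expected number of points $z\in\Pi\cap(0,R)^d$ with $\lambda_1(D_z)\le\Lambda+d$ is at least $\rho R^d/2$. The corresponding cells lie in a cube of side $R+2$. Hence
\[
\frac{\rho R^d}{2}\le\PP\big((-1,R+1)^d,\Lambda+d\big)\le\kappa_d\,(R+2)^d\,(\Lambda+d)^{d/2}.
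\]
By \eqref{eq:ball}, $(\Lambda+d)^{d/2}\le\Lambda^{d/2}(1+4/d)^{d/2}\le e^2\Lambda^{d/2}$. Letting $R\to\infty$, we obtain
\[
\kappa_d\ge\frac{1}{12e^2\,\omega_d\,\Lambda^{d/2}},\qquad\text{that is,}\qquad\pd\ge\frac{\gamma_d}{12e^2}>\frac{\gamma_d}{90}.\qedhere
\]
\end{proof}

\appendix
\section{Nodal decompositions of signed random graphs}\label{sec:signed}

Let $A$ be the adjacency matrix of the signed graph $G(n,p,q)$, in which each pair of vertices is independently a positive edge with probability $p$ and a negative edge with probability $q$. For $x\in\{\pm1\}^n$, let $\NN(x)$ be the least number of parts in a partition of the vertices into connected induced subgraphs, all of whose edges satisfy $A_{ij}x_ix_j>0$. (The opposite sign convention amounts to exchanging $p$ and $q$.) McKenzie and Urschel \cite{MU} proved that for the signs of a bulk eigenvector, $\NN$ is $\Omega(n/\log n)$ and $o(n)$, and conjectured that it is $\Theta(n/\log n)$. The conjecture holds for all eigenvectors, because it holds for all sign vectors.

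\begin{proposition}
Fix $p,q>0$ with $p+q\le1$. There are constants $c_1,c_2>0$ such that, with probability $1-o(1)$, every $x\in\{\pm1\}^n$ satisfies $c_1n/\log n\le\NN(x)\le c_2n/\log n$.
\end{proposition}

\begin{proof}
The complement of the graph of positive edges is distributed as $G(n,1-p)$, so with probability $1-o(1)$ it has chromatic number $O(n/\log n)$ \cite{GM}. The vertices can then be partitioned into $O(n/\log n)$ cliques of positive edges. Splitting each clique in two according to the signs of $x$ gives the upper bound for every $x$.

The lower bound is the union bound from \cite{MU}. There are at most $(2n)^k$ signed sets of $k$ vertices. Each contains no edge with $A_{ij}x_ix_j<0$ with probability at most $(1-\min\{p,q\})^{\binom k2}$. If $k=\lceil C\log n\rceil$ with $C$ large, the product of these two quantities tends to zero. So with probability $1-o(1)$, every part has fewer than $k$ vertices.
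\end{proof}

\end{document}
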